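\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\begin{flushleft}
{\large\textbf{Uniform power savings for Elekes--Szab\'o problems in o-minimal structures}}
\end{flushleft}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small
\noindent\textbf{Abstract:} An irreducible variety $V\subseteq\C^n$ `admits a power saving' if, for some $\varepsilon>0$, it has $O(N^{\dim V-\varepsilon})$ points on every grid $A_1\times\dots\times A_n$ with $|A_i|\leq N$. Bays and Breuillard determined which varieties do, and left open whether $\varepsilon$ can be taken to depend on $n$ alone. We prove that it can. More generally, we obtain such a gap for systems of fibre-finite relations between points of $\R^m$, definable in an o-minimal structure with analytic cell decomposition, in any arity and codimension and with no general position hypothesis. The systems without a power saving are exactly those having a piece that is given, in suitable analytic coordinates, by weighted polynomials. We also show that the gap Bays and Breuillard proposed for sets in general position in dimension $d\geq2$ does not exist.

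The proof iterates a shrinking argument, modelled on one of Stonestrom for distal groups, until it forces a commutator identity.\newline

\noindent\textbf{Notation:} We write $[n]=\{1,\dots,n\}$, $x_I=(x_i)_{i\in I}$ and $X_I=\prod_{i\in I}X_i$. An `$N$-grid' is a product $A_1\times\dots\times A_n$ of sets of size at most $N$. An analytic map is `\'etale' if it is a local diffeomorphism at every point. Finally, $[g,h]=ghg^{-1}h^{-1}$ for maps $g,h$, and $a\gg b$ means $b=O(a)$.}

\section{Introduction}
An irreducible variety $V\subseteq\C^n$ has $O(N^{\dim V})$ points on any $N$-grid, and the Elekes--Szab\'o problem asks when this exponent can be lowered. For surfaces in $\C^3$, Elekes and Szab\'o \cite{ES} showed that the only non-degenerate obstructions come from one-dimensional algebraic groups. Their theorem moreover exhibits a \textit{gap}: a surface that admits any power saving admits one by an absolute constant, which may be taken to be $1/6$ \cite{RSZ}.

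In \cite{BB}, Bays and Breuillard classified the varieties without a power saving in every arity and codimension. Their method gives no gap, and they raise the question of its existence in Remark 1.14 there. In codimension one, gaps were obtained by Chernikov, Peterzil and Starchenko \cite{CPS}, who also treat o-minimal hypersurfaces with one-dimensional coordinates. Uniform sum-product estimates in one-dimensional groups, one of the intended applications, are proved by diophantine methods in \cite{HMS}. When the coordinates have higher dimension, the results of \cite{ES,BB,CPS} need the sets $A_i$ to be in general position. Without that hypothesis Bays, Dobrowolski and Zou expect nilpotent groups to be responsible, and they have proved this for the graphs of algebraic groups and their actions \cite{BDZ1,BDZ2}.

Here we answer the question of Bays and Breuillard. For varieties in $\C^n$ there is a gap depending only on $n$ (Corollary 3.8), whereas for their higher-dimensional theorem there is none (Proposition 4.1). The positive answer is a special case of a theorem on o-minimal structures such as $\R_{\mathrm{an,exp}}$. Let $Q\subseteq(\R^m)^n$ be a connected system of definable fibre-finite relations, with trivial bound $O(N^r)$. For every $\eta>0$ we find an $\varepsilon>0$, \textit{depending only on $m,n,\eta$}, such that if $Q$ has $N^{r-\varepsilon}$ points on a large $N$-grid, then $N^{r-\eta}$ of them lie on a definable submanifold that is locally given by weighted polynomials (Theorem 3.4). Conversely, no such submanifold admits a power saving.

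Our starting point is Lemma 3.1 of Stonestrom's paper \cite{S}. It shows, by iterating distal regularity, that a product set in a distal group can be shrunk by any prescribed factor at a polynomial cost in the density of the factors. We continue such an iteration until the output has shrunk to a single point, so that an approximate coincidence becomes an exact one. Two changes make this affordable. First, we replace distal regularity by a VC-density bound, whose exponent does not depend on the formulas involved. Second, we charge each round to a new variable, so that no variable is restricted enough to lose its genericity. The exact coincidence that results is the vanishing of an iterated commutator. Shrinking commutators is the classical route to Jordan's theorem, and was used for approximate groups in \cite{BG}; pairs of nearby points were used in the Elekes--Szab\'o problem in \cite{SZ}. We need neither incidence bounds nor a group configuration theorem.

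\section{Preliminaries}
\subsection{O-minimal structures}
Fix an o-minimal expansion of the real field with analytic cell decomposition, for example the real field itself or $\R_{\mathrm{an,exp}}$ \cite{DM}. Sets and maps have `bounded complexity' if they range over a definable family fixed in advance. Implied constants, and the meaning of `$N$ large', may depend on these families and on the numerical parameters, but not on $N$ or on the grid. The exponents in our results never depend on the families.

We use the basic dimension theory of \cite{vdD}, and the following standard form of cell decomposition.

\begin{fact}
A set of bounded complexity has $O(1)$ connected components, each of bounded complexity. It can be partitioned into $O(1)$ `cells', which are connected analytic submanifolds of bounded complexity. Given finitely many maps of bounded complexity, we may arrange that on each cell they are analytic of constant rank, and that those with finite fibres are injective.
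\end{fact}

In particular, an \'etale map of bounded complexity has fibres of size $O(1)$. The uniformity of our results comes from the next fact; see Theorem 1.1 in \cite{ADHMS}.

\begin{fact}
The Boolean algebra generated by $q\geq1$ subsets of $\R^D$ of bounded complexity has $O(q^D)$ atoms.
\end{fact}

Call a subset of a definable set $Y$ `thin' if it has bounded complexity and dimension less than $\dim Y$. Whenever we make an assumption about all thin subsets, it is needed only for one sufficiently large definable family, determined by the other families and the numerical parameters in the statement.

\begin{lemma}
For $i\in[k]$, let $Y_i$ have bounded complexity and let $B_i\subseteq Y_i$ have size at most $N_i$. Suppose every thin subset of $Y_i$ contains at most $\beta N_i$ points of $B_i$. Then a thin subset $Z$ of $\prod_iY_i$ contains at most $k\beta\prod_iN_i$ points of $\prod_iB_i$.
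\end{lemma}
\begin{proof}
The points of $Y_1$ over which the fibre of $Z$ has full dimension form a thin set, and so account for at most $\beta\prod_iN_i$ points. Apply induction on $k$ to the other fibres.
\end{proof}

An $N$-grid $\prod_iA_i\subseteq\prod_iX_i$ is `$\theta$-spread' if, for each $i$, every thin subset of $X_i$ contains at most $N^{1-\theta}$ points of $A_i$.

\subsection{Webs}
Fix integers $m\geq1$ and $2\leq r<n$, and put $D=mn$. Fix also a connected bipartite graph $\Gamma$ with classes $[r]$ and $[n]\setminus[r]$, and for $j>r$ let $S_j\subseteq[r]$ be the set of neighbours of $j$.

\begin{definition}
A relation between points of $\R^m$ is `fibre-finite' if fixing all but one of its arguments always leaves finitely many values for the remaining one. A set $Q\subseteq(\R^m)^n$ is `$\Gamma$-finite' if, for each $j>r$, its projection to the coordinates in $S_j\cup\{j\}$ is fibre-finite.
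\end{definition}

The usual Elekes--Szab\'o setting is the case $n=r+1$. By a `basis' we mean either $[r]$ or a set $([r]\setminus\{i\})\cup\{j\}$ with $i\in S_j$. The projection of a $\Gamma$-finite set to any basis has finite fibres. So a $\Gamma$-finite set of bounded complexity has $O(N^r)$ points on an $N$-grid.

\begin{definition}
Let $X_1,\dots,X_n\subseteq\R^m$ be definable analytic submanifolds of a common dimension $d\geq1$. A `web' is a connected definable analytic submanifold $W\subseteq\prod_iX_i$ which, near each of its points $o$, is given by analytic equations
$$x_j=F_j(x_{S_j})\qquad(j>r),$$
with $\partial F_j/\partial x_i$ invertible for every $i\in S_j$. It is `polynomial' if for each $o$ there are positive integers $w_1,\dots,w_d$, and analytic coordinates on each $X_i$ centred at $o_i$, in which the $l$-th component of every $F_j$ is a polynomial of weighted degree at most $w_l$. Here the $l$-th coordinate on each $X_i$ has weight $w_l$.
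\end{definition}

For $d=1$ this says that $W$ is locally linear after a coordinatewise change of variables. For $d=2$ an example, with weights $1$ and $4$, is the graph of $(a,b)*(a',b')=(a+a',b+b'+a^2a'^2)$; compare Section 4 of \cite{BB}.

Let $W$ be a web with a base point $o$. For an edge $ij$ of $\Gamma$ with $i\leq r$, call $p=x_{[r]\setminus\{i\}}$ the `parameter' of the edge. Both $(p,x_i)$ and $(p,x_j)$ are \'etale on $W$, so near $o$ we have $x_j=\tau_p(x_i)$ for a local diffeomorphism $\tau_p$. We attach $\tau_p$ to the step from $i$ to $j$, and $\tau_p^{-1}$ to the reverse step. Composing these maps along a walk in $\Gamma$, with a separate parameter for each step, gives the `transport' $g$ along the walk. If $g'$ is obtained from $g$ by giving the last step a new parameter, we call $g^{-1}g'$ the `twist' along the walk. All of these are analytic germs, jointly in the point and the parameters, at the values given by $o$.

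\section{Main Result}
We begin with the shrinking step, which takes the place of Lemma 3.1 in \cite{S}. Its proof is the usual random sampling argument for $\varepsilon$-nets \cite{HW}.

\begin{lemma}
Let $N\geq2$ and $B,K\geq1$, and let $U\subseteq\R^D$ have size at most $N^{r}$. For each $e$ in a non-empty finite set $E$, let $\mathcal F_e$ be a collection of $O(B)$ subsets of $\R^D$ of bounded complexity. Then $U$ has a partition into $O((BK\log N)^D)$ parts such that any two points in the same part are separated by a member of $\mathcal F_e$ for at most $|E|/K$ values of $e$.
\end{lemma}
\begin{proof}
Choose $\lceil3rK\ln N\rceil$ elements of $E$ independently and uniformly at random. A pair of points that is separated for more than $|E|/K$ values of $e$ is separated for none of the chosen values with probability at most $N^{-3r}$. So some choice separates all such pairs. Partition $U$ according to the atoms generated by the chosen collections, and apply Fact 2.2.
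\end{proof}

Next we iterate this step. Note that the length of the commutator below does not depend on $\ell$.

\begin{lemma}
Let $\theta\in(0,1)$ and $s=\lceil8D/\theta\rceil$. For every $\ell\geq1$ there is $\kappa>0$, depending only on $m,n,\theta,\ell$, such that the following holds for large $N$. Let $W$ be a web of bounded complexity with at least $N^{r-\kappa}$ points on a $\theta$-spread $N$-grid. Then, at any base point, the twists $t_0,\dots,t_s$ along any walks $\gamma_0,\dots,\gamma_s$ of length at most $\ell$ with a common initial vertex satisfy
$$[t_s,[t_{s-1},\dots,[t_1,t_0]\dots]]=\id$$
identically in their parameters.
\end{lemma}
\begin{proof}
We show that $\kappa=\theta/(32D(s+1)\ell\,3^{s+1})$ works. Let $\prod_iA_i$ be the grid and $o$ the base point.

\medskip\noindent\textit{Step 1: a single walk.} Let $\gamma$ go out along $\gamma_0$ and back, then out along $\gamma_1$ and back, and so on, and finally out along $\gamma_s$. Write its vertices as $i_0,\dots,i_h$, so that $h\leq2(s+1)\ell$. Mark the last outward step of each $\gamma_k$ and call its parameter $u_k$. Let $c$ be the tuple of all the unmarked parameters. Cutting $\gamma$ after each marked step gives transports $T_0,\dots,T_s$, where $T_k$ depends only on $c$ and $u_k$. Write $T_k'$ for $T_k$ with a new parameter $u_k'$ in place of $u_k$, and define
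$$\sigma_0=T_0'T_0^{-1},\qquad \sigma_k=\big(T_k'\sigma_{k-1}(T_k')^{-1}\big)\big(T_k\sigma_{k-1}T_k^{-1}\big)^{-1}.$$
It is enough to prove that $\sigma_s=\id$. Indeed, give each return step the parameter of the outward step it undoes. Then $g_k=T_k\cdots T_0$ is the transport along $\gamma_k$, and $t_k=g_k^{-1}T_k'T_{k-1}\cdots T_0$. Hence $g_0^{-1}\sigma_0g_0=t_0$ and $g_k^{-1}\sigma_kg_k=[t_k,g_{k-1}^{-1}\sigma_{k-1}g_{k-1}]$.

For $-1\leq k\leq s$ we put
$$R=N^{r-1},\qquad L=N^{\theta/2},\qquad K_k=N^{3^{k-s}\theta/(8D)},\qquad \Pi_k=NR^h(R/L)^{k+1}.$$
Let $B=\lceil N^{1/s}\rceil$ and order $\R^m$ lexicographically. For $0\leq k\leq s$, divide each $A_i$ into `$k$-blocks' of $B^{s-k}$ consecutive elements, the last block possibly being shorter. There is one $0$-block, each $(k-1)$-block is a union of at most $B$ $k$-blocks, and the $s$-blocks are singletons. Let $U_k$ be the product of those $A_i$ that correspond to the entries of $u_k$, so that $|U_k|\leq R$.

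\medskip\noindent\textit{Step 2: chains.} A `chain' is a tuple $(x^1,\dots,x^h)\in W^h$ with $x^b_{i_b}=x^{b+1}_{i_b}$ for $1\leq b<h$. The point $x^b$ supplies a parameter for the $b$-th step of $\gamma$, so a chain has parameters $v=(c,u_0,\dots,u_s)$. Put $y_{-1}=x^1_{i_0}$, and put $y_k=x^b_{i_b}$ if the step with parameter $u_k$ is the $b$-th. The chains form an analytic manifold on which each $(v,y_k)$ is \'etale. Let $M_{-1}$ be the connected component of its base point $(o,\dots,o)$.

Let $G=W\cap\prod_iA_i$. The fibres $W\cap\{x_i=a\}$, for $i\in[n]$ and $a\in A_i$, have at most $CN$ connected components in total, where $C=O(1)$. Repeatedly delete all remaining points of $G$ in any such component that contains fewer than $|G|/(2CN)$ of them. At least half of $G$ survives. Let $\Omega_{-1}$ be the set of chains of surviving points in which $x^b$ and $x^{b+1}$ always lie in the same component of their fibre over $X_{i_b}$. Then $|\Omega_{-1}|\gg|G|(|G|/N)^{h-1}\geq\Pi_{-1}N^{-h\kappa}$. Since $K_{-1}\geq N^{2h\kappa}$, we get $|\Omega_{-1}|\geq\Pi_{-1}/K_{-1}$.

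Moreover $\Omega_{-1}\subseteq M_{-1}$. To see this, move $x^h$ to $x^{h-1}$ within their fibre, then move both together to $x^{h-2}$ within the next fibre, and so on. This joins the chain to a constant chain, which can be moved to the base point because $W$ is connected.

\medskip\noindent\textit{Step 3: the iteration.} For $k=0,\dots,s$ we construct a partition $\mathcal P_k$ of $U_k$ into $O(L)$ parts of size at most $R/L$, a connected analytic manifold $M_k$ with a base point, and a finite set $\Omega_k\subseteq M_k$. The manifold carries analytic maps
$$v=(c,u_0,u_0',\dots,u_k,u_k',u_{k+1},\dots,u_s)\qquad\text{and}\qquad y_a,z_a\quad(k\leq a\leq s).$$
The manifold and the maps have bounded complexity and do not depend on the grid. We require the following.
\begin{enumerate}
\item[(i)] Each $(v,y_a)$ and each $(v,z_a)$ is \'etale. For $a>k$, near every point, $y_a$ is a function of $(y_{a-1},c,u_a)$ and $z_a$ is a function of $(z_{a-1},c,u_a)$.
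\item[(ii)] Near the base point both of these functions are $T_a$, and $z_k=\sigma_k(y_k)$.
\item[(iii)] On $\Omega_k$, all entries of these maps lie in the appropriate sets $A_i$. For $a\leq k$ the points $u_a,u_a'$ lie in the same part of $\mathcal P_a$, and for $a\geq k$ the points $y_a,z_a$ lie in the same $k$-block.
\item[(iv)] $|\Omega_k|\geq\Pi_k/K_k$.
\end{enumerate}
On $M_{-1}$ we set $z_a=y_a$. Suppose that stage $k-1$ is complete. Let $\pi$ be the map on $M_{k-1}$ that records all of $v$ except $u_k$, together with $y_k$ if $k\geq1$, or together with $y_{-1}$ if $k=0$. As $(\pi,u_k)$ is \'etale, the pairs $(\omega,\omega')$ with $\pi(\omega)=\pi(\omega')$ form an analytic manifold. Let $M_k$ be its component containing the diagonal, with the diagonal base point. The map $v$ on $M_k$ consists of $v(\omega)$ and $u_k'=u_k(\omega')$. The new maps $y_a$ and $z_a$ are $z_a(\omega)$ and $z_a(\omega')$ respectively.

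Property (i) and the first half of (ii) are inherited from the two factors. For $k=0$, the new $y_0$ and $z_0$ are the images of a common point under $T_0$ and $T_0'$. For $k\geq1$, the new $y_k$ and $z_k$ are the images of a common point under $T_k\sigma_{k-1}T_k^{-1}$ and $T_k'\sigma_{k-1}(T_k')^{-1}$. This gives (ii).

By (iii), $\pi$ takes at most $\Pi_{k-1}/R$ values on $\Omega_{k-1}$. Partition each of the corresponding fibres into $O(1)$ cells on which $u_k$ is injective, and let $E$ be the set of these cells that meet $\Omega_{k-1}$. Thus $|E|=O(\Pi_{k-1}/R)$. Since each $e\in E$ is connected, $e\times e\subseteq M_k$.

If $k=0$, let every $\mathcal F_e$ be empty. If $k\geq1$, then by (i) the old maps $y_k,\dots,y_s$ are constant on $e$. So by (iii), for each $a\geq k$, the values of $z_a$ on $e\cap\Omega_{k-1}$ lie in a single $(k-1)$-block. Let $\mathcal F_e$ consist of the $O(B)$ sets
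$$\{u_k(\omega):\omega\in e,\ z_a(\omega)\leq q\},$$
where $k\leq a\leq s$ and $q$ is the largest element of a $k$-block inside that $(k-1)$-block. These sets have bounded complexity. In either case, if $\omega,\omega'\in e\cap\Omega_{k-1}$ and $\mathcal F_e$ does not separate $u_k(\omega)$ from $u_k(\omega')$, then $z_a(\omega)$ and $z_a(\omega')$ lie in the same $k$-block for all $a\geq k$.

Apply Lemma 3.1 to $U_k$ with $K=K_k$. The number of parts is $O(N^{\theta/4}(\log N)^D)$, which is at most $L$. Subdivide them to get $O(L)$ parts of size at most $R/L$; this is $\mathcal P_k$. By Cauchy--Schwarz, the number of pairs $\omega,\omega'\in\Omega_{k-1}$ that lie in the same cell $e$ and have $u_k(\omega),u_k(\omega')$ in the same part is
$$\gg\frac{|\Omega_{k-1}|^2}{|E|L}\gg\frac{\Pi_k}{K_{k-1}^2}.$$
Such a pair is determined by $e$, $u_k(\omega)$ and $u_k(\omega')$. So the number of them that are separated by $\mathcal F_e$ is at most $(R^2/L)|E|/K_k=O(\Pi_k/K_k)$. Let $\Omega_k$ consist of the others. Then (iii) holds, and (iv) holds for large $N$ because $K_k=K_{k-1}^3$.

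\medskip\noindent\textit{Step 4: the identity.} The $s$-blocks are singletons, so $\Omega_s$ is contained in $Z=\{\omega\in M_s:y_s=z_s\}$. Suppose that $Z\neq M_s$. As $M_s$ is connected and the maps are analytic, $Z$ has empty interior. Its image $Z'$ under the \'etale map $(v,y_s)$ is therefore thin.

By (iii), the image of $\Omega_s$ is covered by $O(L^{s+1})$ product sets, one for each choice of parts $P_a\in\mathcal P_a$. In such a product, $y_s$ and the entries of $c$ range over sets $A_i$, and $u_a,u_a'$ both range over $P_a$. By Lemma 2.3, a thin subset of the parameter space contains at most $rN^{-\theta}R=rN^{-\theta/2}(R/L)$ points of $U_a$, and hence of $P_a$. Apply Lemma 2.3 again, with the size bounds $N$ and $R/L$, whose product is $\Pi_s/L^{s+1}$. We find that $Z'$ contains $O(N^{-\theta/2}\Pi_s/L^{s+1})$ points of each product set. Since $(v,y_s)$ has fibres of size $O(1)$, this gives $|\Omega_s|=O(N^{-\theta/2}\Pi_s)$, contradicting (iv).

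Thus $Z=M_s$, and (i) and (ii) give $\sigma_s=\id$.
\end{proof}

\begin{corollary}
For every $\theta\in(0,1)$ there is $\kappa=\kappa(m,n,\theta)>0$ such that, for large $N$, every web of bounded complexity with at least $N^{r-\kappa}$ points on a $\theta$-spread $N$-grid is polynomial.
\end{corollary}
\begin{proof}
Let $s$ be as in Lemma 3.2, put $\Delta=m\binom{m+s}{m}$, and take the $\kappa$ given there for $\ell=n+n\Delta+1$. Fix a base point $o$ and coordinates centred at each $o_i$.

Consider a walk starting at a vertex $i$, and set all its parameters but the last to $0$. Its twist $t_{p,p'}$ gives vector fields $\xi_{p,\alpha}=\partial t_{p,p'}/\partial p'_\alpha|_{p'=p}$ near $o_i$, analytic in $p$. Let $\g_i^k$ be the Lie algebra of germs generated by the Taylor coefficients in $p$ of these fields, over all walks from $i$ of length at most $k$. It does not depend on the coordinates.

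Differentiate the identity of Lemma 3.2 once in the parameter $p'$ of each twist, at $p'=p$. The result is, up to sign, the iterated bracket of the $s+1$ corresponding fields. This bracket therefore vanishes identically in the $s+1$ independent parameters $p$. Comparing Taylor coefficients shows that $\g_i^k$ is nilpotent of class at most $s$ for $k\leq\ell$.

Since $\Gamma$ is connected and $r\geq2$, some $S_j$ contains distinct vertices $i_1,i_2$. For the step from $i_1$ to $j$, the values at $o_{i_1}$ of the fields $\xi_{0,\alpha}$ include the columns of $(\partial F_j/\partial x_{i_1})^{-1}\partial F_j/\partial x_{i_2}$, and so span the tangent space. Hence every $\g_i^k$ with $k\geq n$ is transitive, and by Lemma A.1 it has dimension at most $\Delta$ if also $k\leq\ell$. So there is $k$ with $n\leq k<\ell$ and $\g_i^k=\g_i^{k+1}$ for all $i$; call these algebras $\g_i$. If $i,j$ are adjacent, then transport with parameter $0$ pulls $\g_j^k$ back into $\g_i^{k+1}$, and vice versa. It thus identifies $\g_i$ with $\g_j$.

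Let $\mathcal O_{i,w}$ be the space of analytic germs at $o_i$ that are killed by every product of $w+1$ elements of $\g_i$. Apply Lemma A.1 at one vertex, and carry its coordinates to the others along a spanning tree. We obtain coordinates, with weights $w_1,\dots,w_d$, in which each $\mathcal O_{i,w}$ is the space of polynomials of weighted degree at most $w$.

Let $j>r$ and $i\in S_j$, and let $f$ be a coordinate of weight $w$ on $X_j$. Expand $f\circ F_j=f\circ\tau_p=\sum_\beta p^\beta f_\beta(x_i)$. Then $f_0\in\mathcal O_{i,w}$. The equations
$$\partial(f\circ\tau_p)/\partial p_\alpha=\xi_{p,\alpha}(f\circ\tau_p)$$
express each $f_\beta$ with $\beta\neq0$ as a sum of terms $\xi f_{\beta'}$ with $\xi\in\g_i$ and $|\beta'|<|\beta|$. By induction, $f_\beta\in\mathcal O_{i,w-1}$ for all $\beta\neq0$.

This holds for every $i\in S_j$. So each monomial of $f\circ F_j$ is either a single variable of weight $w$, or a product of at most $rw$ variables of smaller weight. Replacing every weight $w$ by $(r\max_lw_l)^w$ gives the form required in Definition 2.5.
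\end{proof}

Because $\kappa$ does not depend on the complexity of the web, we can remove the assumption on the grid by induction on dimension.

\begin{theorem}
For every $\eta\in(0,1)$ there is $\varepsilon\in(0,\eta]$, depending only on $m,n,\eta$, such that the following holds for large $N$. If $Q\subseteq(\R^m)^n$ is a $\Gamma$-finite set of bounded complexity with at least $N^{r-\varepsilon}$ points on an $N$-grid, then at least $N^{r-\eta}$ of these points lie on a polynomial web $W\subseteq Q$ of bounded complexity.
\end{theorem}
\begin{proof}
Put $\varepsilon_0=\eta$, and for $k\geq1$ put $\theta_k=\varepsilon_{k-1}/3$ and $\varepsilon_k=\min\{\theta_k,\kappa(m,n,\theta_k)\}/2$. We prove, by induction on $k$ and for all definable families, that $\varepsilon_k$ works whenever $Q\subseteq\prod_iX_i$ for sets $X_i$ of bounded complexity with $\sum_i\dim X_i\leq k$. The theorem is the case $k=mn$. For $k=0$ we have $|Q|=O(1)$, and the statement is vacuous.

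Let $k\geq1$ and $\theta=\theta_k$. At the cost of a constant factor in the number of points, we may assume that each $X_i$ is a cell and that $A_i\subseteq X_i$. As long as some thin $Z\subseteq X_i$ contains more than $N^{1-\theta}$ remaining points of $A_i$, remove these points. For each $i$ this happens at most $N^\theta$ times.

Suppose first that at least half of our points of $Q$ use a removed element. Then, for one of the sets $Z\subseteq X_i$, the set $Q\cap\{x_i\in Z\}$ has $\gg N^{r-\varepsilon_k-\theta}$ points on the grid. This exceeds $N^{r-\varepsilon_{k-1}}$, and the inductive hypothesis applies with $Z$ in place of $X_i$.

Otherwise, $Q$ has $\gg N^{r-\varepsilon_k}$ points on the remaining grid, which is $\theta$-spread. Partition $Q$ into cells on which the projections to all bases have constant rank, and choose a cell $W$ with $\gg N^{r-\varepsilon_k}$ of these points. If $\dim W<\dim X_I$ for some basis $I$, then Lemma 2.3 would bound this number by $O(N^{r-\theta})$. So $\dim W=\dim X_I$ for every basis. As $\Gamma$ is connected, the $X_i$ have a common dimension, and it is positive since $W$ is not a point.

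Each projection $W\to X_I$ has constant rank and finite fibres, and so is \'etale. Thus $W$ is locally a graph $x_j=F_j(x_{[r]})$, with $\partial F_j/\partial x_i$ invertible for $i\in S_j$. By $\Gamma$-finiteness, $F_j$ is locally independent of the variables outside $S_j$. Hence $W$ is a web, and it is polynomial by Corollary 3.3. Since $\varepsilon_k<\eta$, it has enough points.
\end{proof}

For the converse we use a weighted form of the familiar construction with generalized arithmetic progressions; compare \cite{BB,BDZ1}.

\begin{lemma}
Let $W$ be a polynomial web and $\varepsilon>0$. For all large $N$, there is an $N$-grid on which $W$ has at least $N^{r-\varepsilon}$ points.
\end{lemma}
\begin{proof}
Work in the coordinates of Definition 2.5. Consider the monomials of degree at most $k$ in the coefficients of the polynomials $F_j$, and let $h(k)$ be the dimension of their $\Q$-span. This is a Hilbert function, hence eventually polynomial, so $h(k+1)/h(k)\to1$. Let $\Lambda_k(H)$ be the set of integer combinations of these monomials with coefficients of absolute value at most $H$. For fixed $k$, its size has order $H^{h(k)}$.

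For $i\leq r$ and positive integers $J,H$, put
$$A_i=\prod_{l=1}^d(JH)^{-w_l}\Lambda_{kw_l}(H^{w_l}).$$
Fix $J$, depending on $k$, so that for all $H$ these sets lie in the domain of the local equations. For $j>r$ let $A_j$ be their image under $F_j$. By the bound on weighted degrees, $A_j\subseteq\prod_l(JH)^{-w_l}\Lambda_{kw_l+1}(CH^{w_l})$ with $C$ independent of $H$.

Let $a=\sum_lw_lh(kw_l)$ and $a'=\sum_lw_lh(kw_l+1)$. Then $W$ has $\gg H^{ra}$ points on an $O(H^{a'})$-grid. Since $a/a'\to1$ as $k\to\infty$, the lemma follows.
\end{proof}

Together with Theorem 3.4 for $\eta=1/2$, this gives the gap.

\begin{corollary}
There is $\varepsilon(m,n)\in(0,1/2]$ such that every definable $\Gamma$-finite set $Q\subseteq(\R^m)^n$ satisfies exactly one of the following.
\begin{enumerate}
\item[(i)] $Q$ has $O(N^{r-\varepsilon(m,n)})$ points on every $N$-grid.
\item[(ii)] $Q$ contains a polynomial web, and has $N^{r-o(1)}$ points on suitable $N$-grids.
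\end{enumerate}
\end{corollary}

We now return to complex varieties. Following \cite{BB}, two varieties are in `coordinatewise correspondence' if, up to a permutation, they have generic points whose respective coordinates are interalgebraic over $\C$. An irreducible $V\subseteq\C^n$ is `special' if it is in coordinatewise correspondence with a product of connected subgroups of powers of one-dimensional algebraic groups. The following is Theorem 1.4 in \cite{BB}.

\begin{fact}
An irreducible variety $V\subseteq\C^n$ admits no power saving if and only if it is special.
\end{fact}

\begin{corollary}
For every $n$ there is $\varepsilon>0$ such that every irreducible variety $V\subseteq\C^n$ that is not special has $O_V(N^{\dim V-\varepsilon})$ points on every $N$-grid.
\end{corollary}
\begin{proof}
Take $\varepsilon\leq1/2$ with $\varepsilon\leq\varepsilon(2,n')$ for all $3\leq n'\leq n$, and suppose the bound fails for $V$. By Fact 3.7, it suffices to show that $V$ has $N^{r-o(1)}$ points on suitable $N$-grids, where $r=\dim V$.

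Order the coordinates so that $x_1,\dots,x_r$ is a transcendence basis of $\C(V)$. For $j>r$, let $S_j\subseteq[r]$ be the smallest set such that $x_j$ is algebraic over $\C(x_{S_j})$. This defines a bipartite graph $\Gamma$. By irreducibility and comparison of dimensions, $V$ is the product of the closures of its projections to the components of $\Gamma$. The trivial bound for the other factors shows that our bound fails for each factor, and it is enough to treat the factors separately. Those of dimension at most $1$ clearly have grids with the required number of points. So we may assume that $\Gamma$ is connected and $r\geq2$.

Let $f_j$ be the irreducible polynomial relating $x_j$ and $x_{S_j}$; it involves each of these variables. Let $Q\subseteq V$ be the dense open set on which the partial derivatives of every $f_j$ in its variables are all non-zero. Then $Q$ is a semialgebraic $\Gamma$-finite subset of $(\R^2)^n$, and $V\setminus Q$ has $O(N^{r-1})$ points on an $N$-grid. So (i) in Corollary 3.6 fails for $Q$, and (ii) holds.
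\end{proof}

\section{Remarks on the gap in higher dimension}
Bays and Breuillard also pose their question for irreducible $V\subseteq(\C^d)^n$, and more generally for subvarieties of products of $d$-dimensional varieties. In this setting one counts points only on sets in general position. A finite set $X\subseteq\C^d$ is in `coarse $(C,t)$-general position' if every proper irreducible subvariety defined by polynomials of degree at most $C$ contains at most $|X|^{1/t}$ of its points. One says that $V$ `admits a power saving by $\varepsilon$' if, for some $C$ and $t$, it has $O(N^{\dim V-\varepsilon})$ points on every $N^d$-grid with sides in coarse $(C,t)$-general position.

By Theorem 1.11 in \cite{BB}, $V$ admits some power saving if and only if it is not special. Here `special' means being in coordinatewise correspondence with a product of connected subgroups $H\leq G^{n'}$ of the following kind: $G$ is a connected commutative algebraic group, and $\operatorname{Lie}(H)$ is defined by linear equations over a division subring $F$ of $\Q\otimes\operatorname{End}(G)$. We show that the analogue of Corollary 3.8 is false.

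\begin{proposition}
For every $d\geq2$ and $\varepsilon>0$, there is a linear subspace $V\subseteq(\C^d)^4$ that is not special and does not admit a power saving by $\varepsilon$.
\end{proposition}
\begin{proof}
Choose $k\geq1$ with $2d/(k+1)<\varepsilon$. Let $\alpha=2^{1/(k+1)}$, let $\beta$ be transcendental, and put
$$M=\operatorname{diag}(\alpha,\beta,\dots,\beta),\qquad V=\{(x,y,x+y,x+My):x,y\in\C^d\}.$$

Suppose $V$ is special. Differentiating the correspondence at a general point identifies $V$, coordinate by coordinate, with the Lie algebra of a product of groups $H$ as above. Any two of the four coordinates on $V$ are independent and determine the others, so there is only one factor. Its Lie algebra then has the form $\{(x,y,ax+by,cx+ey)\}$ with $a,b,c,e\in F^\times$. Up to conjugacy, the operator $c^{-1}eb^{-1}a$ is unchanged by coordinatewise linear isomorphisms, so $M$ is conjugate to an element of $F$. Hence $f(M)$ is zero or invertible for every rational polynomial $f$. But $M^{k+1}-2$ is neither.

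Now fix $C$ and $t$. Let $L$ be large, and take $g_1,\dots,g_L\in\C^d$ whose coordinates are algebraically independent over $\Q(\beta)$. Let $X$ be the set of sums $\sum_iP_i(M)g_i$, where the $P_i$ are integer polynomials of degree at most $k$ with coefficients of absolute value at most $2T$. Thus $|X|=(4T+1)^{(k+1)L}$. Take $x,y$ given by polynomials of degree less than $k$ with coefficients bounded by $T$. Letting $T\to\infty$ and writing $|X|=N^d$, we get
$$|V\cap X^4|\geq(2T+1)^{2kL}\gg N^{2d-2d/(k+1)}.$$

It remains to check that $X$ is in general position. A point of $X$ is determined by either of the vectors $(P_i(\alpha))_i$ and $(P_i(\beta))_i$. On a given hypersurface of degree at most $C$, choose a maximal list of points of $X$ for which both the first vectors and the second vectors are linearly independent; say it has length $q$. The $dq$ coordinates of these points are algebraically independent over $\Q(\beta)$. The hypersurface has $C'=\binom{C+d}{d}$ coefficients, so $dq\leq C'+(d-1)q$, that is, $q\leq C'$. By maximality, each point of $X$ on the hypersurface has one of its two vectors in the corresponding $q$-dimensional span. There are at most $2|X|^{q/L}$ such points, which is at most $|X|^{1/t}$ once $L>tC'$ and $T$ is large.
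\end{proof}

These examples are linear, so they lie on the polynomial side of Corollary 3.6. What cannot be detected with a uniform gap is the condition that $F$ be a division ring.

We close with two limitations of Theorem 3.4. Our exponent is effective but very small: for fixed $\eta$, the proof bounds $1/\varepsilon$ by a tower of height $O(mn)$. Also, analyticity is what carries the identity in Lemma 3.2 back to the base point, and we have not treated o-minimal structures without analytic cell decomposition.

\appendix
\section{Nilpotent Lie algebras of vector fields}
Polynomial normal forms for nilpotent Lie algebras of vector fields are classical; see for example \cite{K}. We include a proof of the version used above. A Lie algebra of germs of vector fields at a point is `transitive' if its values there span the tangent space.

\begin{lemma}
Let $\g$ be a transitive Lie algebra of germs of analytic vector fields at $0\in\R^d$, nilpotent of class at most $s$. Then $\dim\g\leq d\binom{d+s}{d}$. Moreover, there are analytic coordinates centred at $0$, with positive integer weights, such that for every $w\geq0$ the analytic germs killed by all products of $w+1$ elements of $\g$ are exactly the polynomials of weighted degree at most $w$.
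\end{lemma}
\begin{proof}
Suppose $\xi\in\g$ vanishes at $0$ to order exactly $q\geq1$. For $\zeta\in\g$, the part of $[\zeta,\xi]$ of degree $q-1$ is the derivative of the leading part of $\xi$ in the direction $\zeta(0)$. By transitivity, it is non-zero for some $\zeta$. Repeating this gives a non-zero bracket of length $q+1$, so $q<s$. Thus elements of $\g$ are determined by their $s$-jets, which gives the bound on the dimension.

Let $\mathfrak h$ be the subalgebra of fields vanishing at $0$. Choose a basis of $\g$ containing a basis of $\mathfrak h$ and a basis of each term of the lower central series $\g=\g^{(1)}\supseteq\g^{(2)}\supseteq\cdots$. The weight of a basis element is the largest $a$ for which it lies in $\g^{(a)}$. Order the basis with the elements of $\mathfrak h$ first, and call the remaining ones $\xi_1,\dots,\xi_d$. Use the coordinates
$$(x_1,\dots,x_d)\mapsto\exp(x_d\xi_d)\circ\dots\circ\exp(x_1\xi_1)(0),$$
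and give $x_l$ the weight of $\xi_l$. For any germ $f$ we then have $\partial^\alpha f(0)=(\xi^\alpha f)(0)$, where $\xi^\alpha=\xi_1^{\alpha_1}\cdots\xi_d^{\alpha_d}$.

If $\xi^\alpha$ has weight greater than $w$, then it is a linear combination of products of more than $w$ elements of $\g$. So a germ killed by all such products has weighted degree at most $w$.

Conversely, let $f$ have weighted degree at most $w$. Since $[\g^{(a)},\g^{(b)}]\subseteq\g^{(a+b)}$, reordering writes any product of more than $w$ elements of $\g$ as a combination of ordered monomials of weight greater than $w$. Each of these, applied to $f$, vanishes at $0$: either its leftmost factor lies in $\mathfrak h$, or it is some $\xi^\alpha$. So if $\Theta$ is a product of $w+1$ elements, then $(\xi^\alpha\Theta f)(0)=0$ for all $\alpha$, and therefore $\Theta f=0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ADHMS} M. Aschenbrenner, A. Dolich, D. Haskell, D. Macpherson and S. Starchenko, Vapnik--Chervonenkis density in some theories without the independence property, I, \textit{Trans. Amer. Math. Soc.} 368 (2016).
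\bibitem{BB} M. Bays and E. Breuillard, Projective geometries arising from Elekes--Szab\'o problems, \textit{Ann. Sci. \'Ec. Norm. Sup\'er.} 54 (2021); arXiv:1806.03422.
\bibitem{BDZ1} M. Bays, J. Dobrowolski and T. Zou, Elekes--Szab\'o for groups, and approximate subgroups in weak general position, \textit{Discrete Analysis} 2023:6.
\bibitem{BDZ2} M. Bays, J. Dobrowolski and T. Zou, Elekes--Szab\'o for collinearity on cubic surfaces, arXiv:2212.14059.
\bibitem{BG} E. Breuillard and B. Green, Approximate groups III: the unitary case, \textit{Turkish J. Math.} 36 (2012).
\bibitem{CPS} A. Chernikov, Y. Peterzil and S. Starchenko, Model-theoretic Elekes--Szab\'o for stable and o-minimal hypergraphs, \textit{Duke Math. J.} 173 (2024); arXiv:2104.02235.
\bibitem{vdD} L. van den Dries, \textit{Tame topology and o-minimal structures}, Cambridge University Press, 1998.
\bibitem{DM} L. van den Dries and C. Miller, On the real exponential field with restricted analytic functions, \textit{Israel J. Math.} 85 (1994).
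\bibitem{ES} G. Elekes and E. Szab\'o, How to find groups? (And how to use them in Erd\H{o}s geometry?), \textit{Combinatorica} 32 (2012).
\bibitem{HMS} J. Harrison, A. Mudgal and H. Schmidt, Uniform sum-product phenomenon for algebraic groups and Bremner's conjecture, arXiv:2603.06483.
\bibitem{HW} D. Haussler and E. Welzl, $\varepsilon$-nets and simplex range queries, \textit{Discrete Comput. Geom.} 2 (1987).
\bibitem{K} M. Kawski, Nilpotent Lie algebras of vectorfields, \textit{J. Reine Angew. Math.} 388 (1988).
\bibitem{RSZ} O. E. Raz, M. Sharir and F. de Zeeuw, Polynomials vanishing on Cartesian products: the Elekes--Szab\'o theorem revisited, \textit{Duke Math. J.} 165 (2016).
\bibitem{SZ} J. Solymosi and J. Zahl, Improved Elekes--Szab\'o type estimates using proximity, \textit{J. Combin. Theory Ser. A} 201 (2024).
\bibitem{S} A. Stonestrom, Product-free sets in approximate subgroups of distal groups, arXiv preprint, 2022.
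\end{thebibliography}

\end{document}
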